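\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\fa}{\quad\text{for all }\,}
\newcommand{\qandq}{\quad\text{and}\quad}
\newcommand{\rmd}{\mathrm{d}}

\begin{document}

\title[H\"older conjugacy and the loss of uniform hyperbolicity]{H\"older conjugacy and the loss of uniform hyperbolicity\\ for analytic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Katok asked whether a diffeomorphism that is H\"older conjugate to an Anosov diffeomorphism has to be Anosov. Gogolev found counterexamples of class $C^r$, $r<3$, on the two-torus. This left open whether higher smoothness restores hyperbolicity.\\[0.1cm]
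We show that it does not. Every Anosov diffeomorphism, in any dimension, is H\"older conjugate to a \emph{real-analytic} diffeomorphism that is not Anosov. The Lyapunov exponents of all invariant measures of these examples are bounded away from zero. We also give volume-preserving $C^\infty$ examples on all tori of dimension at least four.
\end{abstract}

\maketitle

\section{Introduction}

Uniform hyperbolicity is a property of the derivative, and a topological conjugacy need not preserve it. Katok \cite{Katok79} and Lewowicz \cite{Lewowicz} constructed diffeomorphisms of the two-torus that are conjugate to an Anosov diffeomorphism but have a neutral fixed point. Near such a point, orbits separate more slowly than exponentially. This cannot happen if the two maps are \emph{H\"older conjugate}, meaning that the conjugacy and its inverse are both H\"older continuous. Since a conjugacy between two Anosov diffeomorphisms always has this regularity, Katok asked for a converse (see \cite{Gogolev}):
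\begin{quote}
\emph{Is every diffeomorphism that is H\"older conjugate to an Anosov diffeomorphism itself Anosov?}
\end{quote}
The question comes from the rigidity theory of higher rank abelian actions, where one has a H\"older conjugacy to an algebraic model and wants to know which elements of the action are Anosov.

The closest earlier work is Gogolev's paper \cite{Gogolev}, which contains two results:
\begin{itemize}
\item[(i)] For each $r<3$, there is a counterexample of class $C^r$ on $\T^2$.
\item[(ii)] The answer is positive for $C^{1+\mathrm{Lip}}$ diffeomorphisms if the two H\"older exponents are sufficiently large. This is due to Fisher.
\end{itemize}
To our knowledge, the question has remained open in class $C^3$ and beyond, and in particular for $C^\infty$ diffeomorphisms. We settle it by proving the following statements:
\begin{itemize}
\item[(i)] Every Anosov diffeomorphism is H\"older conjugate to a $C^\infty$ diffeomorphism that is not Anosov (Theorem~\ref{smooth}), and even to a real-analytic one (Theorem~\ref{analytic}).
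\item[(ii)] The Lyapunov exponents of these examples are bounded away from zero, uniformly over all invariant measures (Theorem~\ref{exponents}).
\item[(iii)] There are volume-preserving $C^\infty$ counterexamples on $\T^m$ for all $m\ge4$ (Theorem~\ref{volume}).
\end{itemize}
We do not decide whether volume-preserving $C^\infty$ counterexamples exist in dimensions two and three.

Each of our examples has a tangent vector that is contracted in both directions of time. Hence zero lies in the dichotomy spectrum \cite{SackerSell} of the derivative, although no Lyapunov exponent comes close to it. Horseshoes with this behaviour were found by Cao, Luzzatto and Rios \cite{CLR}. In the other direction, Castro, Oliveira and Pinheiro \cite{COP} deduce uniform hyperbolicity from a conjugacy and bounds on the periodic exponents, under an additional assumption on the splitting. By (ii), analyticity cannot replace such an assumption.

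Like Gogolev, we create a heteroclinic tangency by a local rotation. Smooth cubic tangencies on the boundary of hyperbolicity were studied on surfaces by Enrich \cite{Enrich} and by Bonatti, D\'iaz and Vuillemin \cite{BDV}, and conditions on the eigenvalues of the saddles already play a role there.

The significance of three derivatives can be explained informally. An orbit passing at distance $D$ from a smooth tangency, near which the invariant directions do not cross, loses a factor $D^2$ of expansion or more. Two area-preserving saddles return just a factor $D^{-2}$, over a time of order $\log(1/D)$, and this leaves no exponential growth. We therefore weaken the contraction at the first saddle and the expansion at the second. The passage then takes much longer, and the remaining directions have time to make up for the loss. Slowing down a periodic orbit is an idea of \cite{Katok79}, but here the orbit stays hyperbolic.

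The material is arranged as follows. Section~\ref{sec:criterion} develops a criterion for H\"older conjugacy. In Section~\ref{sec:smooth}, we construct the smooth examples, and in Section~\ref{sec:analytic}, we make them analytic and estimate their Lyapunov exponents. Section~\ref{sec:volume} treats the volume-preserving case. The classical results that we use are stated in the Appendix.

\section{Exponential expansiveness and H\"older conjugacy}\label{sec:criterion}

In this section, we reduce H\"older conjugacy to estimates on pairs of orbits. These estimates allow hyperbolicity to break down at isolated times.

Throughout, $M$ is a closed connected Riemannian manifold of dimension $m$ with distance $d$. Given a diffeomorphism $f$ and two points $z,z'\in M$, we write
\[
d_k:=d\big(f^k(z),f^k(z')\big)\fa k\in\Z\,.
\]

\begin{definition}[Exponential expansiveness]
A diffeomorphism $f$ is called \emph{exponentially expansive} with constant $\delta>0$ if there exist $C,\gamma>0$ such that for all $z,z'\in M$ and $N\in\N$,
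\[
\max_{|k|\le N}d_k\le\delta\quad\text{implies}\quad d_0\le Ce^{-\gamma N}\,.
\]
\end{definition}

Near an Anosov diffeomorphism, this is the only property that has to be checked.

\begin{proposition}\label{conjugacy}
Let $g$ be an Anosov diffeomorphism and $\delta>0$. Then there is a $C^0$ neighbourhood of $g$ in which every diffeomorphism that is exponentially expansive with constant $\delta$ is H\"older conjugate to $g$.
\end{proposition}

\begin{proof}
Decreasing $\delta$, we may assume that $g$ is exponentially expansive with constant $\delta$. If $f$ is close to $g$, topological stability (see Appendix) provides a continuous surjection $h$ with $h\circ f=g\circ h$ that moves points by at most $\delta/3$. Let $\Lambda>1$ be a Lipschitz constant of $f^{\pm1}$ and $g^{\pm1}$, and choose $C,\gamma$ that work for both maps.

If $d(z,z')\le\Lambda^{-N}\delta/3$, then the $f$-orbits of $z,z'$ are $\delta/3$-close for $|k|\le N$. The $g$-orbits of $h(z),h(z')$ are then $\delta$-close at these times, so that $d(h(z),h(z'))\le Ce^{-\gamma N}$. Thus, $h$ is H\"older continuous. In the same way, $d(h(z),h(z'))\le\Lambda^{-N}\delta/3$ implies $d(z,z')\le Ce^{-\gamma N}$. Hence $h$ is injective, and its inverse is H\"older continuous.
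\end{proof}

We now fix an Anosov diffeomorphism $g$ with splitting $E^u\oplus E^s$. Choose $\theta_0<1$ and a continuous norm of the form $|v|=\max\{|v^u|,|v^s|\}$ in which $Dg|_{E^s}$ and $Dg^{-1}|_{E^u}$ have norm at most $\theta_0$. We call a vector \emph{unstable} if $|v^u|\ge|v^s|$ and \emph{stable} if $|v^s|\ge|v^u|$. For two orbits of another diffeomorphism $f$, we define
\[
v_k:=\exp_{f^k(z)}^{-1}\big(f^k(z')\big)
\]
whenever $d_k$ is small. Then $|v_k|$ is comparable to $d_k$.

\begin{definition}[Hyperbolic interval]
Let $\theta\in(0,1)$ and $z\ne z'$. An interval $[j,k]$ with integer endpoints $j<k$ is called \emph{$\theta$-hyperbolic} for the pair $z,z'$ if
\begin{itemize}
\item[(i)] $|v_j|\le\theta^{k-j}|v_k|$ in case $v_j$ is unstable, and
\item[(ii)] $|v_k|\le\theta^{k-j}|v_j|$ in case $v_k$ is stable.
\end{itemize}
\end{definition}

A single step is hyperbolic as long as the pair moves almost as it would under $g$.

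\begin{lemma}\label{step}
For every $\theta\in(\theta_0,1)$, there is a $\delta\in(0,1)$ with the following property. Let $f=g'\circ R$, where $R$ is a diffeomorphism and $g'$ is $\delta$-close to $g$ in $C^1$. If
\[
0<d(z,z')\le\delta\qandq d(R(z),z)+d(R(z'),z')\le\delta\,d(z,z')\,,
\]
then $[0,1]$ is $\theta$-hyperbolic for $z,z'$.
\end{lemma}

\begin{proof}
Otherwise, there are counterexamples with $\delta\to0$. Along a subsequence, $v_0/|v_0|$ converges to a unit vector $w$, and then $v_1/|v_0|$ converges to $Dg\,w$. In the limit, either $w$ is unstable and $|w|\ge\theta|Dg\,w|$, or $Dg\,w$ is stable and $|Dg\,w|\ge\theta|w|$. Both contradict $\theta>\theta_0$.
\end{proof}

The next proposition shows that steps which are not hyperbolic do no harm, provided that each of them lies in the middle of a longer hyperbolic interval.

\begin{proposition}\label{criterion}
Let $f$ be a diffeomorphism, $\theta\in(0,1)$ and $C_0>0$, and let $\delta\in(0,1)$ be small enough for $v_k$ to be defined when $d_k\le\delta$. Suppose that to each pair $z\ne z'$, one can assign a set of \emph{critical times} $t\in\Z$ and integers $n_t\ge1$ such that the following holds:
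\begin{itemize}
\item[(i)] The intervals $[t-n_t,t+n_t]$, with $t$ critical, are pairwise disjoint.
\item[(ii)] $d_t\le C_0\theta^{n_t}$ for every critical time $t$.
\item[(iii)] Each interval $[k,k+1]$ with $k$ not critical, and each interval $[t-n_t,t+n_t]$ with $t$ critical, is $\theta$-hyperbolic provided that the two orbits are $\delta$-close on it.
\end{itemize}
Then $f$ is exponentially expansive with constant $\delta$.
\end{proposition}

\begin{proof}
We write $C$ for various constants that do not depend on the pair. Let $0<d_0\le\delta$ and $\ell:=1+|\log d_0|$, and let $I$ be the largest interval of integers containing $0$ on which $d_k\le\delta$. It suffices to find an endpoint of $I$ of modulus at most $C\ell$. Since $f^{\pm1}$ are Lipschitz, we have
\begin{equation}\label{lipschitz}
|\log d_k|\le\ell+C|k|\fa k\in\Z\,.
\end{equation}

\emph{Step 1.} If $[j,k]$ is $\theta$-hyperbolic and $v_j$ is unstable, then $v_k$ is unstable too, since otherwise $|v_j|<|v_k|<|v_j|$. Consider a chain of adjacent $\theta$-hyperbolic intervals in $I$ that starts at a time $j$ with $v_j$ unstable. It follows that
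\begin{equation}\label{chain}
|v_k|\ge\theta^{-(k-j)}|v_j|\quad\text{at all its endpoints }k\,.
\end{equation}
As $|v_k|$ is bounded on $I$, we see from \eqref{lipschitz} that the chain has length at most $C(\ell+|j|)$. The same holds for chains that run backwards from a stable vector.

\emph{Step 2.} Apply Step 1 to unit intervals starting at $0$, forwards if $v_0$ is unstable and backwards otherwise. Within $C\ell$ steps, we reach an endpoint of $I$ or a step $[t,t+1]$ with $t$ critical. In the second case, (ii) and \eqref{lipschitz} give $n_t\le C\ell$, so that $j:=t-n_t$ satisfies $|j|\le C\ell$. We may assume that $j\in I$, since otherwise we are done.

\emph{Step 3.} The intervals in (i) and the unit intervals between them cover $\R$ without overlap. We call their endpoints \emph{nodes}; in particular, $j$ is a node. Suppose that $v_j$ is unstable. By Step 1, there is a last node $k$ in $I$, we have $|k|\le C\ell$, and $v_k$ is unstable.

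If the next node is $k+1$, then $I$ ends at $k$. Otherwise, the next node is $k+2n$, where $k+n$ is critical and $k,\dots,k+n-1$ are not. Applying Step 1 to the unit intervals between $k$ and $k+n$, we find that $I$ ends within $C\ell$ steps from $k$ or that $n\le C\ell$. Since $k+2n\notin I$, the claim follows in both cases. If $v_j$ is stable, the same argument applies backwards in time.
\end{proof}

\section{A smooth heteroclinic tangency}\label{sec:smooth}

We describe the local rotation in Subsection~\ref{sub:twist} and prepare the two saddles in Subsection~\ref{sub:saddles}. In Subsection~\ref{sub:passage}, we combine the two and verify the hypotheses of Proposition~\ref{criterion}.

\subsection{The local rotation}\label{sub:twist}

We write points of $\R^m=\R^{m_u}\times\R^{m_s}$ as $z=(x,y)$, where $m_u,m_s\ge1$. The Euclidean norm is denoted by $\norm\cdot$, and the closed ball of radius $\rho$ around the origin by $B_\rho$.

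\begin{lemma}\label{twist}
For every $\eta\in(0,1)$, there is a $K>0$ such that for all $\rho\in(0,1)$, there exists a $C^\infty$ diffeomorphism $R$ of $\R^m$ with the following properties:
\begin{itemize}
\item[(i)] $R$ is the identity outside $B_{\eta\rho}$. It preserves Lebesgue measure, the norm, and all coordinates except $x_1$ and $y_1$.
\item[(ii)] $DR(0)$ maps $\partial_{x_1}$ to $\partial_{y_1}$, and $\norm{DR}\le2$ everywhere.
\item[(iii)] The first component of $R$ satisfies $\partial_{x_1}R_1(z)\ge\norm z^2/K$ on $B_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a smooth non-increasing function $\vartheta:[0,\infty)\to[0,\pi/2]$ with $\vartheta(\tau)=\pi/2-\tau^2$ near $0$, with $\vartheta(\tau)=0$ for $\tau\ge\eta$, and with $\tau|\vartheta'(\tau)|\le1$. This is possible because $\int_0^\eta\rmd\tau/\tau=\infty$. Let $R$ rotate the coordinates $(x_1,y_1)$ by the angle $\vartheta(\norm z/\rho)$. It acts as a rotation on each sphere around the origin, and (i) and (ii) follow.

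We have $R_1=x_1\cos\vartheta-y_1\sin\vartheta$. Using $|x_1y_1|\le\norm z^2/2$, we obtain
\[
\partial_{x_1}R_1(z)=\cos\vartheta+\frac{|\vartheta'|}{\rho\norm z}\big(x_1^2\sin\vartheta+x_1y_1\cos\vartheta\big)\ge\tfrac12\cos\vartheta\,,
\]
where $\vartheta$ and $\vartheta'$ are evaluated at $\norm z/\rho$. By monotonicity, the right hand side is at least $\frac12\cos\vartheta(\norm z)$, and this implies (iii).
\end{proof}

Property (iii) limits how much the rotation can hide the difference between two points.

\begin{lemma}\label{average}
Let $F$ be a $C^1$ function on a convex subset of $B_1$ with $\norm{\nabla F}\le K$ and $\partial_1F(z)\ge\norm z^2/K$. Then $\Psi(z):=(F(z),z_2,\dots,z_m)$ satisfies
\[
D^2\norm{z-z'}\le C\norm{\Psi(z)-\Psi(z')}\,,\quad\text{where }D:=\max\{\norm z,\norm{z'}\}\,,
\]
with a constant $C$ that depends only on $K$.
\end{lemma}

\begin{proof}
The mean of $\norm\cdot^2$ over the segment from $z$ to $z'$ is
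\[
\tfrac13\big(\norm z^2+\langle z,z'\rangle+\norm{z'}^2\big)\ge\tfrac14D^2\,.
\]
Integrating $\nabla F$ along this segment therefore gives
\[
\frac{D^2}{4K}|z_1-z_1'|\le|F(z)-F(z')|+K\norm{(z_2-z_2',\dots,z_m-z_m')}\,.
\]
The assertion follows, since $D\le1$.
\end{proof}

\subsection{Two saddles with slow directions}\label{sub:saddles}

The eigenvalues that we need can be arranged within any H\"older conjugacy class of Anosov diffeomorphisms.

\begin{proposition}\label{saddles}
Every Anosov diffeomorphism is H\"older conjugate to a $C^\infty$ Anosov diffeomorphism $g$ with the following properties. There are $\beta\in(0,1)$, distinct periodic orbits $P,Q$ with $W^u(Q)\cap W^s(P)\ne\emptyset$, and charts centred at the points of $P\cup Q$, such that $g$ has the form $(x,y)\mapsto(L^ux,L^sy)$ near each of these points, where
\begin{itemize}
\item[(i)] along $Q$, the matrix $\beta^{-1}L^s$ is orthogonal and $\norm{(L^u)^{-1}}\le\beta^8$,
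\item[(ii)] along $P$, the matrix $\beta L^u$ is orthogonal and $\norm{L^s}\le\beta^8$.
\end{itemize}
\end{proposition}

\begin{proof}
By structural stability, we may start from a $C^\infty$ Anosov diffeomorphism $g_0$. Choose distinct periodic orbits $P,Q$ in one of its basic sets. Take an adapted metric and $\beta<1$ such that $Dg_0|_{E^s}$ and $Dg_0^{-1}|_{E^u}$ have norm at most $\beta^8$. At each point of $P\cup Q$, choose a smooth chart whose derivative identifies $E^u\oplus E^s$ isometrically with $\R^{m_u}\times\R^{m_s}$. In these charts, $g_0$ is given by maps $G(z)=L_0z+O(\norm z^2)$ with $L_0$ block diagonal.

Along $Q$, write the stable block of $L_0$ as $OS$, with $O$ orthogonal and $S$ positive definite, and deform it through $O((1-\tau)S+\tau\beta I)$, $\tau\in[0,1]$. Along $P$, deform the unstable block in the same way, with $\beta^{-1}$ in place of $\beta$. This defines paths of invertible block diagonal matrices $L_\tau$ with $\norm{L^s_\tau}\le\beta$ and $\norm{(L^u_\tau)^{-1}}\le\beta$.

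Given $\eps>0$, let $\chi:\R^m\to[0,1]$ be smooth, equal to $1$ near $0$ and supported in $B_\eps$, with $\norm z\,\norm{\nabla\chi(z)}\le\eps$. For $\sigma\in[0,1]$, define $g_\sigma$ by replacing each $G$ with
\[
G_\sigma(z):=L_{\sigma\chi(z)}z+(1-\sigma\chi(z))\big(G(z)-L_0z\big)\,.
\]
On $B_\eps$, we have $G_\sigma(z)=O(\eps)$ and $DG_\sigma(z)=L_{\sigma\chi(z)}+O(\eps)$. For small $\eps$, each $g_\sigma$ is thus a local diffeomorphism homotopic to $g_0$, and hence a diffeomorphism. The splitting and the adapted metric of $g_0$ are continuous, so $g_\sigma$ satisfies the cone criterion with respect to them and is Anosov.

Structural stability along this path yields a H\"older conjugacy from $g_0$ to $g:=g_1$ that fixes $P$ and $Q$. In particular, $W^u(Q)\cap W^s(P)$ remains nonempty.
\end{proof}

\subsection{Passage through the tangency}\label{sub:passage}

Let $g$ be as in Proposition~\ref{saddles}, and fix $r\in W^u(Q)\cap W^s(P)$. Since $P\ne Q$, the compact sets
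\begin{equation}\label{three}
Q\cup\{g^{-k}(r):k\ge1\}\,,\qquad\{r\}\,,\qquad P\cup\{g^k(r):k\ge1\}
\end{equation}
are pairwise disjoint. Choose $b>0$ such that $g^{\pm1}$ are linear on the ball $B_{2b}$ of each chart. Then choose $k_0\ge1$ such that $g^{\pm k}(r)$ lie in the corresponding balls $B_{b/2}$ for all $k\ge k_0$. Near $r$, we define
\[
X:=x\circ g^{k_0}\qandq Y:=y\circ g^{-k_0}\,.
\]
Both maps vanish at $r$, and the kernels of their derivatives there are $E^s(r)$ and $E^u(r)$, respectively. Hence $(X,Y)$ is a chart centred at $r$. We use it to identify a neighbourhood of $r$ with a neighbourhood of $0\in\R^m$.

We fix the remaining constants in the following order. Let $\theta_0$ and $|\cdot|$ be as in Section~\ref{sec:criterion}, let $\max\{\theta_0,\beta^{1/4}\}<\theta<1$, and take $\delta$ from Lemma~\ref{step}. Choose $\eta\in(0,1/4)$ such that for all small $\rho$,
\begin{equation}\label{eta}
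\operatorname{diam}B_{\eta\rho}\le\delta\,d\big(B_{\eta\rho},M\setminus B_{\rho/2}\big)\,,
\end{equation}
where the balls are taken in the chart at $r$. Finally, for small $\rho$, let $R$ be the map of Lemma~\ref{twist} in this chart, extended by the identity, and set
\[
f:=g\circ R\,.
\]
From now on, $C$ denotes constants that are independent of $\rho$ and of the points considered.

The following lemma contains the three estimates on which the construction rests.

\begin{lemma}\label{passage}
Let $\rho$ be sufficiently small, and let $z\ne z'$ satisfy
\[
D:=\max\{\norm{z-r},\norm{z'-r}\}\le\rho\,.
\]
Define $n\in\N$ by $\beta^{3n+3}<D\le\beta^{3n}$. Then the following statements hold:
\begin{itemize}
\item[(i)] For $|k|\le n$, both $f^k(z)$ and $f^k(z')$ are within distance $C\beta^n$ of $f^k(r)$.
\item[(ii)] If $v_{-n}$ is unstable, then $d_{-n}\le C\beta^{7n}d_0$. If $v_n$ is stable, then $d_n\le C\beta^{7n}d_0$.
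\item[(iii)] $d_0\le C\beta^{-6n}(d_{-n}+d_n)$.
\end{itemize}
\end{lemma}

\begin{proof}
Note that $n\to\infty$ as $\rho\to0$, uniformly in $z$ and $z'$.

(i) In the charts around $Q$, the map $g^{-1}$ has Lipschitz constant less than $\beta^{-2}$, and the same is true for $g$ in the charts around $P$. The map $R$ and the first $k_0$ steps in either direction expand distances by a bounded factor. By induction on $|k|\le n$, we obtain
\[
d\big(f^k(z),f^k(r)\big)\le C\beta^{-2|k|}D\le C\beta^n\,.
\]
Indeed, for small $\rho$, this bound keeps the orbit outside the support of $R$ when $k\ne0$, because the sets \eqref{three} are disjoint. It also keeps the orbit in the balls $B_b$ when $|k|\ge k_0$, so the induction can be continued. The same applies to $z'$.

(ii) At time $-n$, both points are close to a point of $Q$, at which $E^u\oplus E^s$ is the coordinate splitting. If $v_{-n}$ is unstable, the differences of their coordinates therefore lie in a fixed cone $\norm{\Delta y}\le C\norm{\Delta x}$. Near $Q$, this cone is mapped strictly into itself, and in it, $\norm{\Delta x}$ grows by a factor greater than $\beta^{-7}$ in each step. Thus,
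\[
d_{-n}\le C\beta^{7(n-k_0)}d_{-k_0}\le C\beta^{7n}d_0\,.
\]
The second statement follows in the same way, using $g^{-1}$ near $P$.

(iii) Set $\Psi:=(X\circ R,Y)$. In the chart at $r$, this is the map $z\mapsto(R_1(z),z_2,\dots,z_m)$, so Lemmas~\ref{twist} and~\ref{average} yield
\begin{equation}\label{lower}
D^2d_0\le C\norm{\Psi(z)-\Psi(z')}\,.
\end{equation}
On the other hand, $\Psi=(x\circ f^{k_0},y\circ f^{-k_0})$. Near $Q$, the map $g$ does not increase differences of $y$, and near $P$, the map $g^{-1}$ does not increase differences of $x$. Consequently,
\begin{equation}\label{upper}
\norm{\Psi(z)-\Psi(z')}\le C(d_{-n}+d_n)\,.
\end{equation}
Since $D>\beta^{3n+3}$, these two inequalities imply (iii).
\end{proof}

The gain in (ii) exceeds the loss in (iii) by an exponential factor. This answers Katok's question in the smooth category.

\begin{theorem}[Smooth counterexamples]\label{smooth}
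Every Anosov diffeomorphism of a closed connected manifold is H\"older conjugate to a $C^\infty$ diffeomorphism that is not Anosov.
\end{theorem}

\begin{proof}
By Proposition~\ref{saddles}, it suffices to treat the map $g$ considered above. We show that $f=g\circ R$ has the required properties when $\rho$ is small.

\emph{Step 1.} The orbit of $r$ is the same for $f$ and $g$, and it meets the support of $R$ only at $r$. The vector $w:=\partial_{x_1}$ belongs to $E^u(r)$, while $DR(r)w=\partial_{y_1}$ belongs to $E^s(r)$. Hence $Df^kw\to0$ both as $k\to\infty$ and as $k\to-\infty$, and $f$ is not Anosov.

\emph{Step 2.} We verify the hypotheses of Proposition~\ref{criterion}. Given $z\ne z'$, call $t$ critical if the pair $f^t(z),f^t(z')$ satisfies the assumption $D\le\rho$ of Lemma~\ref{passage}, and let $n_t$ be the associated integer.

Fix disjoint neighbourhoods of the three sets \eqref{three}. By Lemma~\ref{passage}~(i), for small $\rho$, the orbit of $z$ lies in the first of them during the $n_t$ steps before a critical time $t$, in the second at time $t$, and in the third during the $n_t$ steps after $t$. The intervals $[t-n_t,t+n_t]$ are therefore pairwise disjoint. Moreover, $d_t\le C\beta^{3n_t}\le C\theta^{n_t}$.

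If $k$ is not critical, at least one of the two points lies outside $B_{\rho/2}$ at time $k$ and is fixed by $R$. By \eqref{eta}, the other one is moved by at most $\delta d_k$. Lemma~\ref{step} shows that $[k,k+1]$ is $\theta$-hyperbolic if $d_k\le\delta$.

It remains to consider a critical time, which we may take to be $0$. Put $n:=n_0$. If $v_{-n}$ is unstable, then Lemma~\ref{passage}~(ii) and (iii) give
\begin{equation}\label{gain}
d_{-n}\le C\beta^n(d_{-n}+d_n)\,.
\end{equation}
Since $n$ is large and $\theta^2>\beta^{1/2}$, this implies $|v_{-n}|\le C\beta^n|v_n|\le\theta^{2n}|v_n|$. Likewise, $|v_n|\le\theta^{2n}|v_{-n}|$ if $v_n$ is stable. Thus, $[-n,n]$ is $\theta$-hyperbolic.

\emph{Step 3.} By Proposition~\ref{criterion}, $f$ is exponentially expansive with constant $\delta$. This constant does not depend on $\rho$, and $f\to g$ uniformly as $\rho\to0$. Proposition~\ref{conjugacy} now completes the proof.
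\end{proof}

\section{Real-analytic examples}\label{sec:analytic}

An analytic approximation of the map just constructed will in general destroy the tangency. We show in this section that $m+1$ parameters suffice to restore it in the form required by Lemma~\ref{passage}. Recall that every smooth manifold carries a compatible real-analytic structure.

\begin{theorem}[Analytic counterexamples]\label{analytic}
Every Anosov diffeomorphism of a closed connected real-analytic manifold is H\"older conjugate to a real-analytic diffeomorphism that is not Anosov.
\end{theorem}

\begin{proof}
We keep the notation of Subsection~\ref{sub:passage}, with $\rho$ small. The parameters introduced below will be small in terms of $\rho$, but the constants $C$ remain independent of $\rho$. The proof has four steps.

\emph{Step 1.} We embed $f$ in a family. For small $\mu=(\mu_1,\mu_2,\mu_3)\in\R^{m_u}\times\R^{m_s}\times\R$, use a cutoff function to define a smooth family of diffeomorphisms $R_\mu$, supported in $B_{\eta\rho}$, such that $R_\mu=R$ for $\mu=0$ and
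\begin{equation}\label{unfolding}
R_\mu(z)=R\big(z-(0,\mu_2)\big)+(\mu_1+\mu_3x_1e_1,0)
\end{equation}
on a fixed neighbourhood of the origin. Here $e_1$ is the first basis vector of $\R^{m_u}$.

Analytic smoothing (see Appendix) gives diffeomorphisms $f_{\sigma,\mu}$, jointly $C^\infty$ in the point and the small parameters $(\sigma,\mu)$, such that $f_{0,\mu}=g\circ R_\mu$ and $f_{\sigma,\mu}$ is real-analytic for $\sigma\ne0$. We write
\[
f_{\sigma,\mu}=g'\circ R_\mu\,.
\]
Then $g'$ depends smoothly on the parameters and equals $g$ for $\sigma=0$. Let $P'$ and $Q'$ be the periodic orbits of $g'$ that continue $P$ and $Q$.

\emph{Step 2.} We find substitutes for the linear coordinates. More precisely, we claim that on the balls $B_b$ around $Q$, there is an $\R^{m_s}$-valued function $\tilde y$ with the following properties:
\begin{itemize}
\item[(i)] $\tilde y$ is jointly $C^4$ in the point and the parameters, and $\tilde y=y$ for $\sigma=0$.
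\item[(ii)] $\{\tilde y=0\}$ is the local unstable manifold of $Q'$.
\item[(iii)] $g'$ does not increase differences of $\tilde y$.
\end{itemize}

Cutting off the difference between $g'$ and $g$ outside $B_b$, we extend $g'$ to a diffeomorphism $G$ of $Q\times\R^m$. It differs from the linear map by a compactly supported term that vanishes for $\sigma=0$. The unstable bundle of $G$ is a field of graphs of linear maps $\R^{m_u}\to\R^{m_s}$, invariant under the graph transform.

For $\sigma=0$, the graph transform contracts by a factor at most $\beta^9$, and $G^{-1}$ has Lipschitz constant $\beta^{-1}$. Regard the parameters as additional base variables fixed by $G$. If they are small, and if the metric on the parameter space is multiplied by a large constant, these two bounds change arbitrarily little. Since $\beta^9\beta^{-4}<1$, the invariant section theorem (see Appendix) shows that the unstable bundle is jointly $C^4$.

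The unstable leaves of $G$ are graphs over $\R^{m_u}$. Define $\tilde y(z)$ as the $y$-coordinate at which the leaf through $z$ meets $\{x=0\}$, minus the same quantity for the point of $Q'$ in that chart. This coordinate is found by integrating a $C^4$ differential equation along a ray in $\R^{m_u}$, so (i) and (ii) hold. As $G$ permutes the leaves, we have $\tilde y\circ G=\varphi\circ\tilde y$ in each chart. On bounded sets, $\varphi$ is $C^1$-close to $L^s$, which has norm $\beta<1$. This proves (iii).

Applying the same argument to the inverse of $g'$, we obtain a function $\tilde x$ near $P$. It equals $x$ for $\sigma=0$, its zero set is the local stable manifold of $P'$, and its differences are not increased by $(g')^{-1}$.

\emph{Step 3.} We choose the parameters. On the ball $B_{3\rho}$ around $r$, define
\[
\Psi:=\big(\tilde x\circ(g')^{k_0}\circ R_\mu,\;\tilde y\circ(g')^{-k_0}\big)\qandq J:=\det D\Psi\,.
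\]
The function $J$ is jointly $C^3$. For $(\sigma,\mu)=0$, it equals $\partial_{x_1}R_1$, which vanishes at the origin and is at least $\norm z^2/K$. For small parameters, $J$ therefore has a unique minimum point $r'$, depending in a $C^2$ way on $(\sigma,\mu)$, and
\begin{equation}\label{morse}
J(z)-J(r')\ge\frac{\norm{z-r'}^2}{2K}\fa z\in B_{3\rho}\,.
\end{equation}
For $\sigma=0$, formula \eqref{unfolding} gives $J(z)=\partial_{x_1}R_1(z-(0,\mu_2))+\mu_3$ near the origin. Hence
\[
r'=(0,\mu_2)\qandq\big(\Psi(r'),J(r')\big)=(\mu_1,\mu_2,\mu_3)\,.
\]
By the implicit function theorem, there is a continuous curve $\mu(\sigma)$ with $\mu(0)=0$ along which
\begin{equation}\label{tuned}
\Psi(r')=0\qandq J(r')=0\,.
\end{equation}
From now on, $f$ denotes the real-analytic diffeomorphism $f_{\sigma,\mu(\sigma)}$ for a small $\sigma\ne0$.

The first equation in \eqref{tuned} says that $r'$ lies on the unstable manifold of $Q'$ and $R_\mu(r')$ on the stable manifold of $P'$, both taken with respect to $g'$. As $\sigma\to0$, the corresponding half-orbits converge uniformly to those of $r$. They thus avoid the support of $R_\mu$ at all nonzero times, and together they form the $f$-orbit of $r'$.

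The second equation provides a nonzero vector $w\in\ker D\Psi(r')$. It is tangent to the first of these manifolds, and $DR_\mu w$ is tangent to the second. Hence $Df^kw\to0$ as $k\to\pm\infty$, and $f$ is not Anosov.

\emph{Step 4.} We show that Lemma~\ref{passage} holds with $r'$ in place of $r$. The proofs of (i) and (ii) use a bound on the derivative of $R$, the Lipschitz bound $\beta^{-2}$, and a strictly invariant cone with expansion greater than $\beta^{-7}$. All of these persist for $R_\mu$ and $g'$. Inequality \eqref{upper} follows from Step~2.

To prove \eqref{lower}, consider $\Xi(z):=(z_1-r_1',\Psi_2(z),\dots,\Psi_m(z))$. This map is $C^1$-close to the identity on $B_{3\rho}$, and $\Xi(r')=0$. In particular, its image contains $B_{2\rho}$, and it sends all points with $\norm{z-r'}\le\rho$ into $B_{2\rho}$. On this ball, the function $F:=\Psi_1\circ\Xi^{-1}$ has gradient at most $3$. By \eqref{morse} and \eqref{tuned},
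\[
\partial_1F(\Xi(z))=\frac{J(z)}{\det D\Xi(z)}\ge\frac{\norm{\Xi(z)}^2}{4K}\,.
\]
Lemma~\ref{average}, applied to $\Psi\circ\Xi^{-1}$, now gives \eqref{lower}, and (iii) follows.

Steps 2 and 3 in the proof of Theorem~\ref{smooth} use only Lemmas~\ref{step} and~\ref{passage}, condition \eqref{eta} and the separation of the sets \eqref{three}. They therefore apply to $f=g'\circ R_\mu$, with critical times defined by the distance to $r'$. We conclude that $f$ is H\"older conjugate to $g$.
\end{proof}

The failure of uniform hyperbolicity in these examples is invisible to invariant measures, and in particular to periodic orbits.

\begin{theorem}[Lyapunov exponents]\label{exponents}
Let $f$ be one of the diffeomorphisms constructed in Theorems~\ref{smooth} and~\ref{analytic}. Then every Lyapunov exponent $\lambda$ of every ergodic invariant probability measure of $f$ satisfies $|\lambda|\ge\log(1/\theta)$.
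\end{theorem}

\begin{proof}
The orbit of tangency is infinite and hence has measure zero. By the Multiplicative Ergodic Theorem, there are a point $z$ outside this orbit and a vector $w\in T_zM$ with
\[
\lim_{k\to\pm\infty}\frac1k\log|Df^kw|=\lambda\,.
\]
Consider the pairs $z$ and $z'=\exp_z(\tau w)$ as $\tau\to0^+$. For each fixed $t$, the possible values of $n_t$ are bounded, because $f^t(z)$ is not the point of tangency. Along a diagonal subsequence, the criticality of each $t$ and the value of $n_t$ are therefore eventually constant.

The limiting intervals $[t-n_t,t+n_t]$ and the unit intervals between them cover $\R$ without overlap, and each of them is eventually $\theta$-hyperbolic. Fix one of their endpoints $j$. Passing to a further subsequence, we may assume that $v_j$ is always unstable or always stable. In the first case, we divide \eqref{chain} by $\tau$ and pass to the limit. This gives $|Df^kw|\ge\theta^{-(k-j)}|Df^jw|$ at all later endpoints $k$, so that $\lambda\ge\log(1/\theta)$. In the second case, we obtain $\lambda\le\log\theta$ in the same way.
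\end{proof}

\section{Volume-preserving examples}\label{sec:volume}

The saddles in Proposition~\ref{saddles} were obtained by changing Jacobians, which is not allowed in the volume-preserving setting. In this section, we obtain the long passage times from a weakly hyperbolic factor instead.

\begin{theorem}[Volume-preserving counterexamples]\label{volume}
For every $m\ge4$, there is a volume-preserving $C^\infty$ diffeomorphism of $\T^m$ that is H\"older conjugate to a hyperbolic automorphism and is not Anosov.
\end{theorem}

\begin{proof}
Let $A$ be a hyperbolic automorphism of $\T^{m-2}$, and choose $\beta<1$ with $\norm{A^{\pm1}}\le\beta^{-1}$. Let $\tilde A$ be a hyperbolic automorphism of $\T^2$ with eigenvalues $\nu^{\pm1}$, where $\nu\ge\beta^{-7}$, and set $g:=A\times\tilde A$.

We use linear unstable coordinates $x$ and stable coordinates $y$, where $x_1,y_1$ belong to the second factor and all others to the first. Let $|\cdot|$ be the maximum of $|x_1|$, $|y_1|$ and adapted norms of the unstable and stable components in the first factor. Choose $\theta$, $\delta$ and $\eta$ as in Subsection~\ref{sub:passage}.

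Let $a\in\T^{m-2}$ be a heteroclinic point between two distinct periodic orbits of $A$, and put $r:=(a,0)$. Take the map $R$ of Lemma~\ref{twist} in the above coordinates centred at $r$, and set $f:=g\circ R$. Then $f$ preserves volume and acts as $A$ on the first factor. As in Step~1 of the proof of Theorem~\ref{smooth}, it is not Anosov when $\rho$ is small.

Define critical times and the integers $n_t$ as before. For $n_t$ steps on either side of a critical time, the first components of both orbits stay within $C\beta^{2n_t}$ of the orbit of $a$. It follows again that the intervals $[t-n_t,t+n_t]$ are disjoint, and that on each of them, $R$ acts only at time $t$. Condition (ii) of Proposition~\ref{criterion} and the steps at non-critical times are treated as before.

Now let $0$ be a critical time, put $n:=n_0$, and suppose that the two orbits are $\delta$-close on $[-n,n]$. Except at time $0$, their difference evolves linearly. Its stable part is contracted forwards and its unstable part backwards, so \eqref{upper} holds for $\Psi:=(x\circ R,y)$. Together with \eqref{lower}, this gives
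\[
d_0\le C\beta^{-6n}(d_{-n}+d_n)\,.
\]
Assume that $v_{-n}$ is unstable. We distinguish two cases.

\emph{Case (i).} The norm of $v_{-n}$ is attained by its $x_1$-component. Then $d_{-n}\le C\nu^{-n}d_0\le C\beta^{7n}d_0$. This yields \eqref{gain}, and hence $|v_{-n}|\le\theta^{2n}|v_n|$.

\emph{Case (ii).} The norm of $v_{-n}$ is attained by its unstable component in the first factor. This component is not affected by $R$, so $|v_{-n}|\le\theta_0^{2n}|v_n|$.

A stable vector $v_n$ is treated symmetrically. Thus, $[-n,n]$ is $\theta$-hyperbolic. By Propositions~\ref{criterion} and~\ref{conjugacy}, $f$ is H\"older conjugate to $g$ for small $\rho$.
\end{proof}

\section*{Appendix}

\emph{Anosov diffeomorphisms.} A $C^1$ diffeomorphism $g$ of $M$ is called \emph{Anosov} if there is a continuous invariant splitting $TM=E^u\oplus E^s$ such that $Dg^k|_{E^s}$ and $Dg^{-k}|_{E^u}$ tend to zero exponentially as $k\to\infty$, uniformly on $M$. In particular, no nonzero tangent vector has a bounded orbit. We use the following facts from \cite{KH,Shub}.

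There is an \emph{adapted} continuous metric, in which the two bundles are orthogonal and the contraction takes place in one step. Conversely, by the \emph{cone criterion}, a diffeomorphism is Anosov if its derivative and the inverse of its derivative strictly preserve and uniformly expand the cones $|v^u|\ge|v^s|$ and $|v^s|\ge|v^u|$, respectively, of some continuous splitting.

Anosov diffeomorphisms are exponentially expansive; this also follows from Lemma~\ref{step} and Proposition~\ref{criterion}, with no critical times. They have an infinite basic set, since an attractor contains unstable manifolds. Periodic orbits are dense in a basic set, and any two of them are joined by a heteroclinic orbit.

\emph{Structural and topological stability.} Every diffeomorphism that is $C^1$-close to an Anosov diffeomorphism $g$ is Anosov and H\"older conjugate to $g$, by a conjugacy close to the identity \cite[Chapters~18 and~19]{KH}. Moreover, for every $\eps>0$ and every homeomorphism $f$ that is sufficiently $C^0$-close to $g$, there is a continuous surjection $h:M\to M$ with $h\circ f=g\circ h$ and $d(h(z),z)\le\eps$ for all $z$ \cite{Walters}.

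\emph{Invariant sections.} Consider a $C^k$ map $(z,p)\mapsto(H(z),F(z,p))$, where $H$ is a diffeomorphism of the base and $F(z,\cdot)$ maps a closed ball of a finite-dimensional normed space into itself with Lipschitz constant at most $\kappa<1$. Suppose that the derivatives of $F$ and $H^{-1}$ of orders $1,\dots,k$ are bounded and that
\[
\kappa\operatorname{Lip}(H^{-1})^k<1\,.
\]
Then the unique invariant section is of class $C^k$; see \cite{HPS} and \cite[Chapter~5]{Shub}. We also use the Hadamard--Perron theorem \cite[Section~6.2]{KH}: for a sequence of maps of $\R^m$ that are uniformly $C^1$-close to block diagonal hyperbolic linear maps, the unstable manifold of every orbit is a graph over $\R^{m_u}$ tangent to the unstable bundle.

\emph{Analytic smoothing.} A closed real-analytic manifold $M$ embeds analytically in some $\R^N$ \cite{Grauert}, and the nearest point retraction $\pi$ of a tubular neighbourhood is analytic. Given a smooth family of diffeomorphisms of $M$, extend it to a smooth family $F_\mu:\R^N\to\R^N$ with a common compact support, and define
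\[
f_{\sigma,\mu}(z):=\pi\Big(\int_{\R^N}F_\mu(z+\sigma w)\,\gamma_N(\rmd w)\Big)\fa z\in M\,,
\]
where $\gamma_N$ is the standard Gaussian measure. For small parameters, these maps are diffeomorphisms that are jointly smooth in $(z,\sigma,\mu)$. They coincide with the given family for $\sigma=0$ and are real-analytic for $\sigma\ne0$.

\end{document}
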